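\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{claim}{Claim}[section]
\newtheorem{lemma}[claim]{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[claim]{Proposition}
\newtheorem{corollary}[claim]{Corollary}
\newtheorem{definition}[claim]{Definition}

\def\<{\langle}
\def\>{\rangle}
\def\eps{\varepsilon}
\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\E{\mathbb{E}}
\def\Ext{\mathsf{Ext}}
\def\Tr{\mathrm{Tr}}
\def\tr{\mathrm{tr}}
\def\rank{\mathrm{rank}}
\def\Hmin{H_{\min}}
\def\ind{\mathbb{I}}
\def\cA{\mathcal{A}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}

\title{Two-Source Extractors for Entangled Sources\\ of Entropy Rate One Third}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two devices share an entangled state of arbitrary dimension and, without
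communicating, each produces a string of $n$ bits. Each string has
min-entropy $k$ conditional on the quantum system of the other device.
We study the problem of turning the two strings into uniform bits by a
deterministic function. The inner product does this when $k>n/2$. To our
knowledge no function, explicit or otherwise, was known to work below this
value.

We give an explicit extractor for $k\ge(1/3+\delta)n$, for every $\delta>0$.
It has linear output length and exponentially small error, is strong in
either source, and is secure against quantum side information. The proof
combines the positivity of quantum collision probabilities with the
negative sign of a Gauss sum. The output remains close to uniform for
commuting-operator devices. In that model we show that the rate $1/3$ is
optimal among all functions whose sign matrix has a truncated singular
value decomposition with bounded entries.
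\end{abstract}

\tableofcontents

\section{Introduction}

Physical sources of randomness are imperfect, and no deterministic
procedure can purify a single source about which only the min-entropy is
known. The classical remedy is to use two independent sources. Independence
of two physical systems is, however, difficult to guarantee. An
experimenter can stop two devices from communicating, but cannot check
that they do not share an entangled state from their common past.

In the entangled extraction problem, a pure state $\psi$ is shared between
two systems $A$ and $B$. The first device measures $A$ and outputs
$X\in\{0,1\}^n$. The second measures $B$ and outputs $Y\in\{0,1\}^n$.
Nothing is assumed about the dimensions, and only two promises are made.
\begin{description}
\item[Entropy of $X$:] No measurement of $B$ guesses $X$ with probability
larger than $2^{-k_1}$.
\item[Entropy of $Y$:] No measurement of $A$ guesses $Y$ with probability
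larger than $2^{-k_2}$.
\end{description}
We seek a function $\Ext$ such that $\Ext(X,Y)$ is close to uniform, also
in the eyes of an adversary to whom the devices leak quantum information.
Section~\ref{sec:Main} contains the formal definition. The ratios $k_1/n$
and $k_2/n$ are the \emph{entropy rates}.

If $\psi$ is a product state, this is the classical two-source problem.
Chor and Goldreich \cite{CG88} showed that the inner product works when
$k_1+k_2>n$, and that a random function works for logarithmic entropy.
For explicit functions, the rate $1/2$ stood for almost twenty years.
Raz \cite{Raz05} lowered the rate of one source, and Bourgain \cite{Bou05}
lowered both. Much stronger results have followed, see for instance
\cite{Lew19,CZ19,Li26}.

Quantum adversaries were first considered by Kasher and Kempe
\cite{KK12}. Later work \cite{CLW14,APS16} transferred classical
extractors to models in which the sources are independent, either
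initially or conditionally on the side information. Entangled sources need
not have either property. Aggarwal, Boddu, Jain and Obremski \cite{ABJO21}
introduced an adversary who can simulate all of these models. The
formulation by the two promises above is due to Boddu, Jain and Kapshikar
\cite{BJK21}, who used it to construct non-malleable extractors.
Sandfuchs, Ferradini and Renner \cite{SFR25} studied it under the name of
\emph{two-process extraction}, and applied it to device-independent
randomness amplification.

These papers prove that the inner product and its relatives remain secure,
under conditions that require at least $k_1+k_2>n$. There are two
obstacles to going further.
\begin{itemize}
\item[$(i)$] The security proofs amount to a bound on the operator norm of
the sign matrix of the extractor. Every $2^n\times2^n$ sign matrix has norm
at least $2^{n/2}$, so such a bound cannot give rates below $1/2$.
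\item[$(ii)$] The classical existence proof is a union bound over pairs of
sources. It is not available here, because the dimension of $\psi$ is
unbounded.
\end{itemize}
As far as we know, it was therefore open whether any extractor exists when
both rates are below $1/2$.

We answer this question by an explicit construction. It extracts $t$ bits
with error $\eps$ as soon as
\begin{align}
k_1,k_2\;\ge\;\frac n3+\frac43\Big(t+\log\frac1\eps\Big)+5,
\label{eq:First}
\end{align}
provided $t+\log(1/\eps)\le n/8-3$. The output stays close to uniform when
either one of the sources is revealed. The function is evaluated by a few
operations in finite fields.

We complement this statement in three ways.
\begin{itemize}
\item The construction also handles unequal rates
$\rho_1\ge\rho_2>1/4$ with $\rho_1+2\rho_2>1$.
\item Our analysis is sharp for equal rates. Finite-dimensional sources of
rate close to $1/3$ bias the output by a constant.
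\item The output remains close to uniform when the devices are modeled by
commuting operators. In this model the rate $1/3$ cannot be improved by any
function whose sign matrix has a best approximation of rank $2^{2n/3}$
with bounded entries. We do not prove optimality among \emph{all}
functions.
\end{itemize}

Section~\ref{sec:Main} defines the extractor, states the results and
derives their consequences. Section~\ref{sec:Strategy} explains the
argument and the origin of the constant $1/3$. The proofs are in
Section~\ref{sec:Proof}.

\section{Main results}\label{sec:Main}

We first define the extractor and state its security in general form. We
then specialize the parameters, and finally turn to lower bounds.
Logarithms are in base two, and $N=2^n$.

\subsection{The extractor and its security}\label{sec:Ext}

Until Section~\ref{sec:Limits} all Hilbert spaces are finite-dimensional.
A \emph{measurement} is a family of positive operators whose sum is at
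most the identity. For a state $\sum_x|x\>\<x|\otimes\rho_x$ of a classical
variable $X$ and a system $C$, the conditional min-entropy is given by
\cite{KRS09}
\begin{align}
2^{-\Hmin(X|C)}=\max\Big\{\sum_x\Tr(\rho_xM_x):\ (M_x)\text{ a measurement on }C\Big\}.
\label{eq:Guess}
\end{align}
An \emph{instrument} from $A$ to $E$ is a family $(\cI_x)$ of completely
positive maps whose sum does not increase the trace. The index $x$ is the
classical output, and $E$ is the system that leaks to the adversary.

\begin{definition}[{\cite[Definition 3.2]{SFR25}}]\label{def:Ext}
A function $\Ext:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^t$ is a
$(k_1,k_2,\eps)$ \emph{two-process extractor, strong in $Y$,} if the
following holds. Let $\psi$ be a pure state on $AB$, and let $(\cI_x)$ and
$(\cJ_y)$ be instruments from $A$ to $E$ and from $B$ to $F$. Suppose that
$\Hmin(X|EB)\ge k_1$ when only $\cI$ is applied, and $\Hmin(Y|A)\ge k_2$
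when only $\cJ$ is applied. Then, when both are applied and
$Z=\Ext(X,Y)$,
\begin{align}
\tfrac12\big\|\rho_{ZYEF}-\omega_Z\otimes\rho_{YEF}\big\|_1\le\eps,
\end{align}
where $\omega_Z$ is the uniform state. Strength in $X$ is defined by
exchanging the two devices.
\end{definition}

Fix integers $m,\ell,t$ with $\ell$ even, $2\le\ell\le m$ and
$1\le t\le\ell/2$. Put $Q=2^m$ and $q=2^\ell$. Let $\F\subset\K$ be the
fields with $Q$ and $Q^2$ elements, and let $\nu(u)=u^{Q+1}$ be the norm
from $\K$ to $\F$. We identify field elements with bit strings by choosing
bases over $\F_2$. Let $\pi:\F\to\F_2^\ell$ return the first $\ell$ bits.
On the additive group $\Gamma=\F\times\K\times\F_2^\ell$ define
\begin{align}
\Phi(a,u,c)=\pi\big(\nu(u)/a\big)+c\qquad\text{for }a\ne0.
\end{align}
Next, view an element of $\F_2^\ell$ as a pair $(b_1,b_2)$ of elements of
the field of size $2^{\ell/2}$, and let $h(b_1,b_2)$ be the first $t$ bits
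of the product $b_1b_2$.

For $i\in\{0,1\}$ let $\Gamma_i$ consist of those $(a,u,c)\in\Gamma$ for
which the first bit of $a$ equals $i$. We identify both sets with
$\{0,1\}^n$, where $n=3m+\ell-1$. The extractor is
\begin{align}
\Ext(x,y)=h\big(\Phi(x+y)\big),\qquad x\in\Gamma_0,\ y\in\Gamma_1 .
\label{eq:ExtDef}
\end{align}
It is well defined, since the first component of $x+y$ is nonzero. It can
be computed in time polynomial in $n$, including the construction of the
fields \cite{Sho90}.

\begin{theorem}\label{thm:main}
For all $k_1,k_2$, the function \eqref{eq:ExtDef} is a $(k_1,k_2,\eps)$
two-process extractor, strong in $X$ and strong in $Y$, with
\begin{align}
\eps=2^{t-\ell/2}\sqrt{\big(2+2^{m+\ell-k_1}\big)\big(2+2^{m+\ell-k_2}\big)}.
\label{eq:Eps}
\end{align}
\end{theorem}

We deduce this in Section~\ref{sec:ProofMain} from an inequality for
families of vectors, Proposition~\ref{prop:main}.

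\subsection{Extraction below rate one half}

Shorter inputs can be padded with zeros, which does not change their
entropy. Theorem~\ref{thm:main} therefore applies to every length
$n\le3m+\ell-1$.

\begin{corollary}\label{cor:balanced}
Let $t\ge1$ and $\eps\in(0,1)$ satisfy $t+\log(1/\eps)\le n/8-3$. There is
an explicit function $\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^t$ that is a
$(k_1,k_2,\eps)$ two-process extractor, strong in either source, whenever
\eqref{eq:First} holds.
\end{corollary}
\begin{proof}
Write $\Lambda=t+\log(1/\eps)$. Take $\ell=2\lceil\Lambda+\log3\rceil$ and
$m=\lceil(n+1-\ell)/3\rceil$. Then $\ell\le2\Lambda+6\le n/4$, and hence
$\ell\le m$. Moreover
\begin{align}
m+\ell\le\frac n3+\frac{2\ell}3+1\le\frac n3+\frac{4\Lambda}3+5 .
\end{align}
Under \eqref{eq:First}, the error \eqref{eq:Eps} is thus at most
$3\cdot2^{t-\ell/2}\le\eps$.
\end{proof}

\begin{corollary}\label{cor:unbalanced}
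Fix $\rho_1\ge\rho_2>1/4$ with $\rho_1+2\rho_2>1$. For all large $n$ there
is an explicit $(\rho_1n,\rho_2n,2^{-\Omega(n)})$ two-process extractor,
strong in either source, with $\Omega(n)$ output bits.
\end{corollary}
\begin{proof}
The assumptions imply $\rho_1>1/3$, so we can choose $\mu$ with
\begin{align}
\max\Big\{\frac14,\frac{1-\rho_1}2\Big\}<\mu<\min\Big\{\rho_2,\frac13\Big\}.
\end{align}
Let $m=\lceil\mu n\rceil$, and let $\ell$ be the least even integer with
$3m+\ell-1\ge n$. For large $n$ we have $\ell=\Omega(n)$, $\ell\le m$ and
$m+\ell\le\rho_1n$. The error is then at most
$2^t\sqrt{3(2^{1-\ell}+2^{m-\rho_2n})}$. This is exponentially small when
$t$ is a small enough multiple of $n$.
\end{proof}

These statements cover the adversaries of \cite{BJK21,ABJO21}. A
$(k_1,k_2)$-qpa-state of \cite{BJK21} is a pure state on
$A=X\hat XA'$ and $B=Y\hat YB'$, where $\hat X,\hat Y$ are copies of $X,Y$,
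such that $\Hmin(X|B)\ge k_1$ and $\Hmin(Y|A)\ge k_2$. It fits
Definition~\ref{def:Ext}, with instruments that read $X$ and $Y$, with $E$
trivial and $F=B'$. The adversary of \cite{ABJO21} starts from uniform
sources and conditions on local outcomes of joint probability $2^{-l}$.
This yields a qpa-state with $k_1,k_2\ge n-l$ \cite{BJK21}.
Corollary~\ref{cor:balanced} thus tolerates $l\le(2/3-\delta)n$, where the
analysis of the inner product in \cite{ABJO21} requires $l<n/2$.

\subsection{Commuting operators and lower bounds}\label{sec:Limits}

A \emph{commuting source} consists of a unit vector $\psi$ in a Hilbert
space $\cH$, a von Neumann algebra $\cA$ on $\cH$ with commutant $\cA'$,
and measurements $(A_x)\subset\cA$ and $(B_y)\subset\cA'$ that sum to the
identity. The pair $(X,Y)$ takes the value $(x,y)$ with probability
$\<\psi,A_xB_y\psi\>$. The source has \emph{entropies $k_1,k_2$} if
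\begin{align}
\sum_x\<\psi,A_xM'_x\psi\>\le2^{-k_1},\qquad
\sum_y\<\psi,M_yB_y\psi\>\le2^{-k_2}
\end{align}
for all measurements $(M'_x)\subset\cA'$ and $(M_y)\subset\cA$. We call the
source \emph{finite-dimensional} if $\cH=A\otimes B$ has finite dimension
and $\cA$ is the algebra of all operators on $A$. This is the setting of
Definition~\ref{def:Ext} without leakage.

\begin{theorem}\label{thm:commuting}
For every commuting source with entropies $k_1,k_2$, the output of
\eqref{eq:ExtDef} is within total variation distance \eqref{eq:Eps} of the
uniform distribution.
\end{theorem}

For lower bounds it suffices to consider one output bit. We describe it by
a sign matrix $S\in\{\pm1\}^{N\times N}$, and call $|\E\,S_{XY}|$ its
\emph{bias}. We write $\|W\|$ for the operator norm of a matrix $W$.

\begin{theorem}\label{thm:attack}
Let $S\in\{\pm1\}^{N\times N}$ and $W\in[-1,1]^{N\times N}$, and suppose
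that $\beta=N^{-2}\sum_{x,y}S_{xy}W_{xy}$ is positive. Then $S$ has bias at
least $\beta/3$
\begin{itemize}
\item[$(a)$] on some finite-dimensional source with both entropies at
least $n-\log(\rank(W)+1)-4$;
\item[$(b)$] on some commuting source with both entropies at least
$n-\log(\|W\|+1)-5$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:optimal}
Let $S\in\{\pm1\}^{N\times N}$.
\begin{itemize}
\item[$(a)$] If $S$ is an output bit of \eqref{eq:ExtDef}, then it has bias
at least $1/3$ on a finite-dimensional source with entropies
$m-5=(n+1-\ell)/3-5$.
\item[$(b)$] Let $L$ be the sum of the $\lfloor N^{2/3}\rfloor$ leading
terms in a singular value decomposition of $S$, and let
$K=\max_{x,y}|L_{xy}|$. Then $S$ has bias at least $1/(6K+6)$ on a
commuting source with entropies $n/3-6$.
\item[$(c)$] If the nonzero singular values of $S$ differ by a factor of
at most $\kappa$, then $S$ has bias at least $1/3$ on a commuting source
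with entropies $(n-2\log\kappa)/3-6$.
\end{itemize}
\end{corollary}
\begin{proof}
$(a)$ By Eq.~\eqref{eq:Factor} below, $\rank(S)+1\le2+(q-1)Q^2\le qQ^2$.
Apply Theorem~\ref{thm:attack}$(a)$ with $W=S$.

$(b)$ The squared singular values of $S$ add up to $N^2$. Hence
$\|S-L\|\le N/\sqrt{N^{2/3}}=N^{2/3}$. The matrices $L/(K+1)$ and
$(S-L)/(K+1)$ have entries in $[-1,1]$, and their values of $\beta$ add up
to $1/(K+1)$. One of these values is at least $1/(2K+2)$. Apply
Theorem~\ref{thm:attack}$(a)$ if it is the first, and
Theorem~\ref{thm:attack}$(b)$ if it is the second.

$(c)$ We have $\rank(S)\,\|S\|^2\le\kappa^2N^2$, so one of $\rank(S)$ and
$\|S\|$ is at most $(\kappa N)^{2/3}$. Take $W=S$.
\end{proof}

Two questions remain open. We do not know whether the dependence on $K$ in
part $(b)$ can be removed. We also do not know whether the commuting
sources in parts $(b)$ and $(c)$ can be replaced by finite-dimensional
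ones. Such an approximation is impossible for general correlations
\cite{JNVWY20}.

\section{Further definitions and proof strategy}\label{sec:Strategy}

Quantum mechanics enters the security proof only through the following
notion.

\begin{definition}
A finite family $(\alpha_z)$ of vectors in a real inner product space is
\emph{$k$-spread} if
\begin{align}
\<\alpha_z,\alpha_{z'}\>\ge0\ \text{ for all }z,z',\qquad
\Big\|\sum_z\alpha_z\Big\|\le1,\qquad
\sum_z\|\alpha_z\|^2\le2^{-k}.
\label{eq:Spread}
\end{align}
\end{definition}

A probability distribution of min-entropy $k$ is a one-dimensional example.
We will see that the law of an entangled pair $(X,Y)$ has the form
$\<\alpha_x,\beta_y\>$, where the two families are $k_1$-spread and
$k_2$-spread. The vectors are those used in \cite[Section 4]{SFR25}. The
last condition in \eqref{eq:Spread} alone gives
\begin{align}
\Big|\sum_{x,y}S_{xy}\<\alpha_x,\beta_y\>\Big|\le\|S\|\,2^{-(k_1+k_2)/2},
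\end{align}
which is the bound that stops at rate $1/2$.

To use the other two conditions, write $S_{xy}=\<f_x,g_y\>$ with vectors
$f_x,g_y$ of dimension $R$. By the Cauchy--Schwarz inequality, it is enough
to bound $\sum_{x,x'}\<f_x,f_{x'}\>\<\alpha_x,\alpha_{x'}\>$ and the
analogous sum for $Y$. Suppose that $\|f_x\|^2\le D$, and that
$\<f_x,f_{x'}\>\le\delta$ for $x\ne x'$, where $\delta\ge0$. Then
\begin{align}
\sum_{x,x'}\<f_x,f_{x'}\>\<\alpha_x,\alpha_{x'}\>\le\delta+D\,2^{-k_1}.
\label{eq:OneSided}
\end{align}
Negative inner products among the $f_x$ cost nothing here, however large
they are. This use of entrywise positivity is the one by which Schrijver's
bound improves on that of Lov\'asz \cite{Sch79}. Constraints of this kind
were brought into the study of quantum-proof extractors in \cite{BFS16}.

We thus need two large systems of vectors. Inner products across the
systems must be $\pm1$, while inner products within a system must never be
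much above zero. We build them from the phases of the quadratic form $\nu$.
This form is anisotropic, and as a consequence its Gauss sums are
\emph{negative}. Inner products within a system are then at most
$q^{-1/2}$, although about a $1/q$ fraction of them are close to
$-q^{1/2}$. For $\ell=m$ this is the classical configuration associated
with the elliptic quadric \cite{CGS78,CK86}. We mostly use $\ell$ much
smaller than $m$. The parameters are
\begin{align}
N\approx Q^3q,\qquad R\approx Q^2q,\qquad D\approx\sqrt R,\qquad
\delta\approx q^{-1/2}.
\end{align}
When $q$ is a small power of $Q$, the right-hand side of
\eqref{eq:OneSided} is small as soon as $2^{k_1}$ is somewhat larger than
$N^{1/3}$.

Theorem~\ref{thm:attack} explains why we take $R\approx N^{2/3}$. Consider
a sign matrix with $R$ equal nonzero singular values, which must be
$N/\sqrt R$. Part $(a)$ breaks it at entropy $\log(N/R)$, and part $(b)$
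breaks it at entropy $\log\sqrt R$. The larger of the two is smallest when
\begin{align}
\frac NR=\sqrt R=N^{1/3}.
\end{align}
In particular a sign matrix of norm $O(\sqrt N)$, such as a random one,
fails for commuting sources below rate $1/2$.

\section{Proofs}\label{sec:Proof}

\subsection{Definitions and notations}

We write $\ind(\cdot)$ for an indicator, $\Tr$ for the trace of a matrix,
and $\tr$ for the trace from a finite field to $\F_2$. Put
$\chi(b)=(-1)^{\tr(b)}$ for $b\in\F$. For $u,w\in\K$ let
$[u,w]=uw^Q+u^Qw\in\F$. This is a nondegenerate $\F$-bilinear form, and
\begin{align}
\nu(u+w)=\nu(u)+\nu(w)+[u,w],\qquad\nu(bu)=b^2\nu(u)\quad(b\in\F).
\label{eq:Polar}
\end{align}
For $s\in\F_2^\ell$ let $\lambda_s\in\F$ be the element for which
$(-1)^{s\cdot\pi(b)}=\chi(\lambda_sb)$ for all $b\in\F$. Since $\pi$ is
onto, $\lambda_s\ne0$ whenever $s\ne0$.

Hermitian matrices are given the inner product $\Tr(\alpha\alpha')$. Two
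positive semidefinite matrices have a nonnegative inner product.
Consequently $0\preceq\alpha\preceq\alpha'$ implies
$\Tr(\alpha^2)\le\Tr(\alpha'^2)$.

\subsection{Main technical result and proof of Theorem \ref{thm:main}}
\label{sec:ProofMain}

For $\eta\in\F_2^t\setminus\{0\}$ let
$S^\eta_{xy}=(-1)^{\eta\cdot\Ext(x,y)}$. Define
\begin{align}
\eps_0=q^{-1/2}\sqrt{(2+Qq\,2^{-k_1})(2+Qq\,2^{-k_2})},
\end{align}
so that the error in \eqref{eq:Eps} is $2^t\eps_0$.

\begin{proposition}\label{prop:main}
Let $(\alpha_x)_{x\in\Gamma_0}$ be $k_1$-spread and let
$(\beta_y)_{y\in\Gamma_1}$ be $k_2$-spread, in the same space. Then for
every $\eta\ne0$,
\begin{align}
\Big|\sum_{x,y}S^\eta_{xy}\<\alpha_x,\beta_y\>\Big|\le\eps_0 .
\end{align}
\end{proposition}

The proposition is proved in Section~\ref{sec:Kernel}. The next lemma
supplies the families to which we apply it. In the setting of
Definition~\ref{def:Ext}, define operators on $EB$ by
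\begin{align}
\rho_x=(\cI_x\otimes\mathrm{id})(|\psi\>\<\psi|),\qquad
\sigma=\sum_x\rho_x,\qquad B_y=1_E\otimes\cJ_y^*(1_F).
\end{align}
Then $\Tr\,\sigma\le1$ and $(B_y)$ is a measurement. Negative powers of
$\sigma$ are taken on its support.

\begin{lemma}\label{lem:spread}
Let $C_y$ be operators on $EB$ with $0\preceq C_y\preceq B_y$, and put
\begin{align}
\alpha_x=\sigma^{-1/4}\rho_x\sigma^{-1/4},\qquad
\beta_y=\sigma^{1/4}C_y\sigma^{1/4}.
\end{align}
Then $\<\alpha_x,\beta_y\>=\Tr(\rho_xC_y)$. The family $(\alpha_x)$ is
$k_1$-spread and the family $(\beta_y)$ is $k_2$-spread.
\end{lemma}
\begin{proof}
The identity holds because the support of $\rho_x$ is contained in that of
$\sigma$. All the $\alpha_x$ and $\beta_y$ are positive semidefinite, which
gives the first condition in \eqref{eq:Spread}. The second follows from
$\sum_x\alpha_x=\sigma^{1/2}$ and
$0\preceq\sum_y\beta_y\preceq\sigma^{1/2}$.

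The operators $M_x=\sigma^{-1/2}\rho_x\sigma^{-1/2}$ form a measurement on
$EB$. By \eqref{eq:Guess},
\begin{align}
\sum_x\Tr(\alpha_x^2)=\sum_x\Tr(\rho_xM_x)\le2^{-k_1}.
\end{align}

It remains to bound $\sum_y\Tr(\beta_y^2)$. Let $V:A\to G\otimes E$ be a
Stinespring dilation of $\sum_x\cI_x$. Then $\|V\|\le1$, and the vector
$\phi=(V\otimes1_B)\psi$ purifies $\sigma$. Take a Schmidt decomposition
$\phi=\sum_i\sqrt{p_i}\,|i\>_G|v_i\>_{EB}$, and define
$\widetilde B_y=\sum_{i,j}\<v_j|B_y|v_i\>\,|i\>\<j|$. This is the transpose
of a compression of $B_y$, so $(\widetilde B_y)$ is a measurement on $G$.
Hence $M_y=V^*(\widetilde B_y\otimes1_E)V$ defines a measurement on $A$.
Using $C_y\preceq B_y$ we get
\begin{align}
\Tr(\beta_y^2)\le\Tr\big(\sigma^{1/2}B_y\sigma^{1/2}B_y\big)
&=\sum_{i,j}\sqrt{p_ip_j}\,\big|\<v_i|B_y|v_j\>\big|^2\nonumber\\
&=\<\phi|\widetilde B_y\otimes B_y|\phi\>
=\<\psi|M_y\otimes\cJ_y^*(1_F)|\psi\>.
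\end{align}
The sum of the last expression over $y$ is the probability of guessing $Y$
by the measurement $(M_y)$ on $A$. It is at most $2^{-k_2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $\eta\ne0$ define Hermitian operators on $EF$ by
\begin{align}
\Delta^\eta_y=\sum_xS^\eta_{xy}\,(\mathrm{id}\otimes\cJ_y)(\rho_x).
\end{align}
Expanding $\ind(\Ext(x,y)=z)$ in the characters of $\F_2^t$ gives
\begin{align}
\rho_{ZYEF}-\omega_Z\otimes\rho_{YEF}
=2^{-t}\sum_{z,y}|z,y\>\<z,y|\otimes\sum_{\eta\ne0}(-1)^{\eta\cdot z}\Delta^\eta_y .
\end{align}
The trace norm of this operator is at most
$\sum_{\eta\ne0}\sum_y\|\Delta^\eta_y\|_1$.

Fix $\eta$. We treat the two signs separately, as in Barak's proof that
classical two-source extractors are strong (see \cite{Rao07}). Let
$\Pi_y^+$ and $\Pi_y^-$ project onto the positive and negative eigenspaces
of $\Delta_y^\eta$, and put
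$C_y^\pm=(\mathrm{id}\otimes\cJ_y^*)(\Pi_y^\pm)$. Complete positivity gives
$0\preceq C_y^\pm\preceq B_y$. Further,
\begin{align}
\sum_y\|\Delta_y^\eta\|_1
=\sum_{x,y}S^\eta_{xy}\Tr(\rho_xC_y^+)-\sum_{x,y}S^\eta_{xy}\Tr(\rho_xC_y^-).
\end{align}
By Lemma~\ref{lem:spread} and Proposition~\ref{prop:main}, each of the two
sums on the right is at most $\eps_0$ in absolute value. The trace distance
is therefore at most $\frac12(2^t-1)\cdot2\eps_0\le2^t\eps_0$.

This proves strength in $Y$. Proposition~\ref{prop:main} treats the two
families alike, so the same argument with the devices exchanged proves
strength in $X$.
\end{proof}

\subsection{A Gauss sum and proof of Proposition \ref{prop:main}}
\label{sec:Kernel}

For $s\in\F_2^\ell\setminus\{0\}$ and $w\in\K$, define a function on
$\Gamma$ by
\begin{align}
v_{s,w}(a,u,c)=Q^{-1/2}\,(-1)^{s\cdot c}\,
\chi\big(\lambda_s(a\,\nu(w)+[u,w])\big).
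\end{align}
It is $Q^{-1/2}$ times a real character of $\Gamma$. Let
\begin{align}
P_s(z,z')=\sum_{w\in\K}v_{s,w}(z)\,v_{s,w}(z'),\qquad P=\sum_{s\ne0}P_s .
\end{align}

\begin{lemma}\label{lem:kernel}
Let $z,z'\in\Gamma$ and write $z+z'=(a,u,c)$. For $s\neq 0$,
\begin{align}
P_s(z,z')=\begin{cases}
-(-1)^{s\cdot\Phi(z+z')}&\text{if }a\ne0,\\
Q\,(-1)^{s\cdot c}\,\ind(u=0)&\text{if }a=0.
\end{cases}
\label{eq:Ps}
\end{align}
Moreover $P(z,z)=Q(q-1)$, and $P(z,z')\le1$ whenever $z\ne z'$.
\end{lemma}
\begin{proof}
By multiplicativity of characters,
\begin{align}
P_s(z,z')=\frac{(-1)^{s\cdot c}}Q\sum_{w\in\K}
\chi\big(\lambda_s(a\,\nu(w)+[u,w])\big).
\label{eq:PsSum}
\end{align}
If $a=0$, the summand is a character of $\K$ that is trivial exactly when
$u=0$. The sum is then $Q^2\,\ind(u=0)$.

Let $a\ne0$. By \eqref{eq:Polar}, and since the characteristic is two,
\begin{align}
a\,\nu(w)+[u,w]=a\,\nu(w+u/a)+\nu(u)/a .
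\end{align}
The norm vanishes only at $0$, and takes each nonzero value of $\F$
exactly $Q+1$ times. Therefore
\begin{align}
\sum_{w\in\K}\chi\big(\lambda_sa\,\nu(w)\big)
=1+(Q+1)\sum_{b\in\F\setminus\{0\}}\chi(b)=-Q .
\end{align}
The sum in \eqref{eq:PsSum} thus equals
$-Q\,\chi(\lambda_s\nu(u)/a)=-Q\,(-1)^{s\cdot\pi(\nu(u)/a)}$. This proves
\eqref{eq:Ps}.

Finally, $\sum_{s\ne0}(-1)^{s\cdot b}=q\,\ind(b=0)-1$ for
$b\in\F_2^\ell$. Summing \eqref{eq:Ps} over $s\neq 0$ gives
\begin{align}
P(z,z')=\begin{cases}
1-q\,\ind(\Phi(z+z')=0)&\text{if }a\ne0,\\
0&\text{if }a=0,\ u\ne0,\\
-Q&\text{if }a=0,\ u=0,\ c\ne0,\\
Q(q-1)&\text{if }z=z',
\end{cases}
\end{align}
and the last claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Since $\eta\ne0$, we have $\eta\cdot h(b_1,b_2)=\tr(\theta b_1b_2)$ for
some nonzero element $\theta$ of the field of size $\sqrt q$. For any
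$s_1,s_2$ in this field, summing first over $b_1$ shows that
\begin{align}
\sum_{b_1,b_2}(-1)^{\tr(\theta b_1b_2+s_1b_1+s_2b_2)}=\pm\sqrt q .
\end{align}
Hence there are signs $\zeta_s\in\{\pm1\}$ such that
$(-1)^{\eta\cdot h(b)}=q^{-1/2}\sum_{s\in\F_2^\ell}\zeta_s(-1)^{s\cdot b}$.
For $x\in\Gamma_0$ and $y\in\Gamma_1$ the first case of \eqref{eq:Ps}
applies, and we obtain
\begin{align}
S^\eta_{xy}=q^{-1/2}\Big(\zeta_0-\sum_{s\ne0}\sum_{w\in\K}
\zeta_s\,v_{s,w}(x)\,v_{s,w}(y)\Big).
\label{eq:Factor}
\end{align}
Put $\bar\alpha=\sum_x\alpha_x$ and
$\hat\alpha_{s,w}=\sum_xv_{s,w}(x)\alpha_x$, and define $\bar\beta$ and
$\hat\beta_{s,w}$ in the same way. By \eqref{eq:Factor} and the
Cauchy--Schwarz inequality,
\begin{align}
\Big|\sum_{x,y}S^\eta_{xy}\<\alpha_x,\beta_y\>\Big|
\le q^{-1/2}
\Big(\|\bar\alpha\|^2+\sum_{s\ne0,\,w}\|\hat\alpha_{s,w}\|^2\Big)^{1/2}
\Big(\|\bar\beta\|^2+\sum_{s\ne0,\,w}\|\hat\beta_{s,w}\|^2\Big)^{1/2}.
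\label{eq:CS}
\end{align}
The inner products $\<\alpha_x,\alpha_{x'}\>$ are nonnegative, so
Lemma~\ref{lem:kernel} can be applied term by term:
\begin{align}
\sum_{s\ne0,\,w}\|\hat\alpha_{s,w}\|^2
=\sum_{x,x'}P(x,x')\<\alpha_x,\alpha_{x'}\>
\le\|\bar\alpha\|^2+Qq\sum_x\|\alpha_x\|^2\le1+Qq\,2^{-k_1}.
\end{align}
The same holds for $(\beta_y)$, with $k_2$ in place of $k_1$. Substituting
in \eqref{eq:CS} gives the bound $\eps_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:commuting}}

We first reduce to the case in which $\psi$ is cyclic and separating for
$\cA$. Let $e\in\cA$ and $e'\in\cA'$ project onto the closures of
$\cA'\psi$ and $\cA\psi$. On $ee'\cH$, the compressions of $\cA$ and $\cA'$
are commutants of each other, and $\psi$ is cyclic for both. Compression
does not change $\<\psi,AB\psi\>$ for $A\in\cA$ and $B\in\cA'$. An element
of $e'\cA'e'$ that annihilates $\psi$ is zero, so compression is an
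isomorphism on $e'\cA'e'$. The same is true for $e\cA e$. Every measurement
in a compressed algebra therefore lifts to the original one, and the
compressed source still has entropies $k_1,k_2$.

Let $J$ and $\Delta$ be the modular conjugation and modular operator of
$(\cA,\psi)$. By the Tomita--Takesaki theorem \cite{Tak03}, we have
$J\cA J=\cA'$, $J\psi=\psi$, and $JA\psi=\Delta^{1/2}A\psi$ for
self-adjoint $A\in\cA$. On the self-adjoint part of $\cA$ define
\begin{align}
(A,A')=\<\psi,A\,JA'J\,\psi\>=\<\Delta^{1/4}A\psi,\Delta^{1/4}A'\psi\>.
\end{align}
The operators $A$ and $JA'J$ commute. Hence $(A,A')$ is real, and it is
nonnegative when $A,A'\succeq0$. The second expression shows that it is an
inner product, and $(1,1)=1$.

Take $\alpha_x=A_x$ and $\beta_y=JB_yJ$. Then
$(\alpha_x,\beta_y)=\<\psi,A_xB_y\psi\>$, and each family sums to $1$.
Since $(JA_xJ)$ is a measurement in $\cA'$ and $(JB_yJ)$ is a measurement
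in $\cA$, we have $\sum_x(\alpha_x,\alpha_x)\le2^{-k_1}$ and
$\sum_y(\beta_y,\beta_y)\le2^{-k_2}$. Proposition~\ref{prop:main} now shows
that every nontrivial character of the output has mean at most $\eps_0$ in
absolute value. By Fourier inversion, the distance from uniform is at most
$2^t\eps_0$. \qed

\subsection{Proof of Theorem \ref{thm:attack}$(a)$}

For $\theta\in\{\pm1/2\}$ let
\begin{align}
\psi=\frac1{N\sqrt Z}\sum_{x,y}(1+\theta W_{xy})\,|x\>|y\>,\qquad
Z=\frac1{N^2}\sum_{x,y}(1+\theta W_{xy})^2\in\Big[\frac14,\frac94\Big].
\end{align}
Both devices measure in the standard basis. Then
$\E\,S_{XY}=(b+2\theta\beta)/Z$, where
$b=N^{-2}\sum_{x,y}S_{xy}(1+W_{xy}^2/4)$ does not depend on $\theta$. For
one of the two signs the bias is at least $4\beta/9\ge\beta/3$.

Write $\psi=\sum_x|x\>\otimes\psi_x$. Then $\|\psi_x\|^2\le9/N$, and the
vectors $\psi_x$ span a space of dimension at most $\rank(W)+1$. Let $\Pi$
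project onto this space. For any measurement $(M_x)$ on the second system,
\begin{align}
\sum_x\<\psi_x,M_x\psi_x\>\le\frac9N\sum_x\Tr(\Pi M_x)
\le\frac{9(\rank(W)+1)}N .
\end{align}
The same bound holds for guessing $Y$. \qed

\subsection{Twisted Gaussian operators}

For part $(b)$ we use the following theorem of Bo\.zejko and Speicher
\cite[Theorems 2.3 and 3.1]{BS94}. Let $H$ be a Hilbert space with a finite
orthonormal basis $(e_a)$. Let $T$ be a self-adjoint operator on
$H\otimes H$ with $\|T\|<1$, and let $T_i$ denote $T$ acting on the factors
$i,i+1$ of a tensor power. Assume that $T_1T_2T_1=T_2T_1T_2$. Sum, over all
permutations of $j$ objects, the product of the $T_i$ along a reduced word
of the permutation. The theorem says that this sum is a positive definite
operator on $H^{\otimes j}$. These operators define an inner product on
$\mathbb C\Omega\oplus H\oplus H^{\otimes2}\oplus\cdots$, and we call the
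completion $\mathcal F_T$. On $\mathcal F_T$ the operator
$d_a^*:\xi\mapsto e_a\otimes\xi$ has norm at most $(1-\|T\|)^{-1/2}$. Its
adjoint satisfies $d_a\Omega=0$ and
\begin{align}
d_a=l_a\,(1+T_1+T_1T_2+\dots+T_1\cdots T_{j-1})\quad\text{on }H^{\otimes j},
\label{eq:Annihilation}
\end{align}
where $l_a$ contracts the first factor with $e_a$.

\begin{lemma}\label{lem:fock}
Let $W\in[-1,1]^{N\times N}$, let $r\ge\|W\|$ be a positive integer, and
let $\theta\in\{\pm1/2\}$. There is a von Neumann algebra $\cN$ with a
faithful normal tracial state $\tau$, and there are positive elements
$G_x,G'_y\in\cN$ of norm at most $16r$, such that
\begin{align}
\tau(G_x)=\tau(G'_y)=1,\qquad\tau(G_xG'_y)=1+\theta W_{xy}.
\end{align}
\end{lemma}
\begin{proof}
\emph{The operator $T$.} Index the basis of $H$ by the symbols
$x_i^0,x_i^1,y_i^0,y_i^1$, where $x$ is a row, $y$ is a column and
$1\le i\le r$. Rows and columns are regarded as distinct. Define a real
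function $\gamma$ on quadruples of symbols by
\begin{align}
\gamma(x_i^0,y_i^0,y_j^1,x_j^1)=\theta W_{xy}/r .
\end{align}
Give the same value to the cyclic shifts of this quadruple and to their
reversals, and put $\gamma=0$ elsewhere. This is consistent, because the
four symbols are of four different types. Set
$\<e_b\otimes e_a,T(e_c\otimes e_d)\>=\gamma(a,b,c,d)$. By the symmetries
of $\gamma$, the operator $T$ is self-adjoint and commutes with the flip of
the two factors.

Split $H\otimes H$ according to the types of the two symbols. Then $T$
exchanges four pairs of summands and vanishes on the others:
\begin{align}
x^0y^0\leftrightarrow x^1y^1,\qquad y^0x^0\leftrightarrow y^1x^1,\qquad
x^0x^1\leftrightarrow y^0y^1,\qquad x^1x^0\leftrightarrow y^1y^0 .
\end{align}
Up to zero rows and columns, the first two blocks are direct sums over
$(x,y)$ of $r\times r$ matrices with all entries $\theta W_{xy}/r$. The
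last two are direct sums over $(i,j)$ of copies of $\theta W/r$. Hence
$\|T\|\le1/2$.

Color the types $x^0,y^1$ red and the types $y^0,x^1$ blue. Then $T$
annihilates two symbols of the same color, and exchanges the colors of two
symbols otherwise. Each of $T_1T_2T_1$ and $T_2T_1T_2$ can therefore be
nonzero on a basis tensor only if its three colors are pairwise different.
This is impossible, so both products vanish. The theorem quoted above
applies, and the operators $s_a=d_a+d_a^*$ have norm at most $2\sqrt2$.

\emph{The trace.} Let $\cM$ be the von Neumann algebra generated by the
$s_a$, and let $\varphi=\<\Omega,\,\cdot\,\Omega\>$. It is known that
cyclic symmetry of $\gamma$ makes $\varphi$ a faithful trace
\cite{BS94,CL23}, and we recall the argument. As $T$ commutes with the
flip, reversal of tensors is a unitary $U$ on $\mathcal F_T$. Put
$\tilde d_b=Ud_bU$ and $\tilde s_b=Us_bU$. The operators $d_a^*$ and
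$\tilde d_b^*$ commute, and so do their adjoints. By
\eqref{eq:Annihilation}, for $\xi\in H^{\otimes j}$,
\begin{align}
(d_a\tilde d_b^*-\tilde d_b^*d_a)\xi=l_aT_1\cdots T_j(\xi\otimes e_b),\qquad
(\tilde d_bd_a^*-d_a^*\tilde d_b)\xi=\tilde l_bT_j\cdots T_1(e_a\otimes\xi),
\end{align}
where $\tilde l_b$ contracts the last factor with $e_b$. For $j=0$ both
operators equal $\delta_{ab}$. For $j\ge1$, their matrix entries from
$(c_1,\dots,c_j)$ to $(c'_1,\dots,c'_j)$ are
\begin{align}
\sum_{b_1,\dots,b_{j-1}}\prod_{i=1}^j\gamma(c_i',b_{i-1},c_i,b_i)
\qquad\text{and}\qquad
\sum_{b_1,\dots,b_{j-1}}\prod_{i=1}^j\gamma(b_i,c_i',b_{i-1},c_i),
\end{align}
with $b_0=a$ and $b_j=b$. These agree by cyclic symmetry, and hence $s_a$
commutes with $\tilde s_b$. The vector $\Omega$ is cyclic for the
$\tilde s_b$, by induction on the tensor degree, so $\varphi$ is faithful
on $\cM$. Since $\tilde s_a\Omega=s_a\Omega$, every $M\in\cM$ satisfies
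$\varphi(Ms_a)=\<\tilde s_a\Omega,M\Omega\>=\varphi(s_aM)$. Thus $\varphi$
is a trace.

\emph{The elements $G_x$ and $G'_y$.} The inner product on $H^{\otimes2}$
is given by $1+T$. Therefore
\begin{align}
\varphi(s_as_b)=\delta_{ab},\qquad
\varphi(s_as_bs_cs_d)=\delta_{ab}\delta_{cd}+\delta_{ad}\delta_{bc}+\gamma(a,b,c,d).
\label{eq:Moments}
\end{align}
Let $\cN$ be the algebra of $2r\times2r$ matrices over $\cM$, with its
normalized trace $\tau$. Index rows and columns by
$\mu=(i,p)\in\{1,\dots,r\}\times\{0,1\}$, and write $x_\mu=x_i^p$ and
$y_\mu=y_i^p$. Define
\begin{align}
G_x=\big(s_{x_\mu}s_{x_{\mu'}}\big)_{\mu,\mu'},\qquad
G'_y=\big(s_{y_\mu}s_{y_{\mu'}}\big)_{\mu,\mu'} .
\end{align}
The matrix $G_x$ is a column times its adjoint. So it is positive, and
$\|G_x\|=\|\sum_\mu s_{x_\mu}^2\|\le16r$. Also $\tau(G_x)=1$ by
\eqref{eq:Moments}. The same holds for $G'_y$. Finally,
\begin{align}
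\tau(G_xG'_y)
=\frac1{2r}\sum_{\mu,\mu'}\varphi\big(s_{x_\mu}s_{x_{\mu'}}s_{y_{\mu'}}s_{y_\mu}\big)
=1+\frac1{2r}\sum_{\mu,\mu'}\gamma(x_\mu,x_{\mu'},y_{\mu'},y_\mu).
\end{align}
In the last sum, the $2r^2$ pairs $\mu,\mu'$ with different superscripts
contribute $\theta W_{xy}/r$ each, and the other pairs contribute zero.
This gives $1+\theta W_{xy}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:attack}$(b)$}

Apply Lemma~\ref{lem:fock} with $r=\lceil\|W\|\rceil$, and put
\begin{align}
G=\frac1N\sum_xG_x,\qquad G'=\frac1N\sum_yG'_y,\qquad
Z=\tau(GG')\in\Big[\frac12,\frac32\Big].
\end{align}
Since $0\preceq G_x/N\preceq G$, there are positive $A_x\in\cN$, supported
on the support of $G$, with $G^{1/2}A_xG^{1/2}=G_x/N$. Their sum is the
support projection of $G$. We add the complementary projection to one of
them, so that $\sum_xA_x=1$. In the same way we obtain positive $B_y$ with
$G'^{1/2}B_yG'^{1/2}=G'_y/N$ and $\sum_yB_y=1$.

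Let $\cH=L^2(\cN,\tau)$ and let $\cA$ be $\cN$ acting by left
multiplication. Its commutant is $\cN$ acting by right multiplication. Let
$A_x$ act on the left and $B_y$ on the right, and take the unit vector
$\psi=Z^{-1/2}G^{1/2}G'^{1/2}$. The outcome $(x,y)$ has probability
\begin{align}
\tau(\psi^*A_x\psi B_y)=\frac{\tau(G_xG'_y)}{N^2Z}=\frac{1+\theta W_{xy}}{N^2Z}.
\end{align}
Hence $\E\,S_{XY}=(b+\theta\beta)/Z$, where $b=N^{-2}\sum_{x,y}S_{xy}$. For
one of the two signs of $\theta$ the bias is at least $\beta/3$.

It remains to bound the guessing probabilities. We have
\begin{align}
\psi^*A_x\psi=\frac{G'^{1/2}G_xG'^{1/2}}{NZ}\preceq\frac{32r}N\,G',\qquad
\psi B_y\psi^*=\frac{G^{1/2}G'_yG^{1/2}}{NZ}\preceq\frac{32r}N\,G .
\end{align}
For every measurement $(M_x)\subset\cN$ it follows that
\begin{align}
\sum_x\tau(\psi^*A_x\psi M_x)\le\frac{32r}N\,\tau(G')=\frac{32r}N .
\end{align}
The second inequality gives the same bound for guessing $Y$. Since
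$r\le\|W\|+1$, both entropies are at least $n-\log(\|W\|+1)-5$. \qed

\begin{thebibliography}{JNVWY20}

\bibitem[ABJO21]{ABJO21}
D.~Aggarwal, N.~G. Boddu, R.~Jain, and M.~Obremski,
\emph{Quantum measurement adversary}, arXiv:2106.02766 (2021).

\bibitem[APS16]{APS16}
R.~Arnon-Friedman, C.~Portmann, and V.~B. Scholz,
\emph{Quantum-proof multi-source randomness extractors in the Markov model},
TQC 2016, arXiv:1510.06743.

\bibitem[BFS16]{BFS16}
M.~Berta, O.~Fawzi, and V.~B. Scholz, \emph{Quantum bilinear optimization},
SIAM J. Optim. \textbf{26} (2016).

\bibitem[BJK21]{BJK21}
N.~G. Boddu, R.~Jain, and U.~Kapshikar,
\emph{Quantum secure non-malleable-extractors}, arXiv preprint (2021).

\bibitem[Bou05]{Bou05}
J.~Bourgain, \emph{More on the sum-product phenomenon in prime fields and
its applications}, Int. J. Number Theory \textbf{1} (2005), 1--32.

\bibitem[BS94]{BS94}
M.~Bo\.zejko and R.~Speicher, \emph{Completely positive maps on Coxeter
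groups, deformed commutation relations, and operator spaces},
Math. Ann. \textbf{300} (1994), 97--120, arXiv:funct-an/9408002.

\bibitem[CG88]{CG88}
B.~Chor and O.~Goldreich, \emph{Unbiased bits from sources of weak
randomness and probabilistic communication complexity},
SIAM J. Comput. \textbf{17} (1988), 230--261.

\bibitem[CGS78]{CGS78}
P.~J. Cameron, J.-M. Goethals, and J.~J. Seidel, \emph{Strongly regular
graphs having strongly regular subconstituents},
J. Algebra \textbf{55} (1978), 257--280.

\bibitem[CK86]{CK86}
R.~Calderbank and W.~M. Kantor, \emph{The geometry of two-weight codes},
Bull. London Math. Soc. \textbf{18} (1986), 97--122.

\bibitem[CL23]{CL23}
R.~Correa da Silva and G.~Lechner, \emph{Modular structure and inclusions of
twisted Araki--Woods algebras}, Comm. Math. Phys. (2023), arXiv:2212.02298.

\bibitem[CLW14]{CLW14}
K.-M. Chung, X.~Li, and X.~Wu, \emph{Multi-source randomness extractors
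against quantum side information, and their applications},
ECCC TR14-149 (2014).

\bibitem[CZ19]{CZ19}
E.~Chattopadhyay and D.~Zuckerman, \emph{Explicit two-source extractors and
resilient functions}, Ann. of Math. \textbf{189} (2019), 653--705.

\bibitem[JNVWY20]{JNVWY20}
Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen,
\emph{MIP$^*$ = RE}, arXiv:2001.04383 (2020).

\bibitem[KK12]{KK12}
R.~Kasher and J.~Kempe, \emph{Two-source extractors secure against quantum
adversaries}, Theory of Computing \textbf{8} (2012), 461--486.

\bibitem[KRS09]{KRS09}
R.~K\"onig, R.~Renner, and C.~Schaffner, \emph{The operational meaning of
min- and max-entropy}, IEEE Trans. Inform. Theory \textbf{55} (2009),
4337--4347.

\bibitem[Lew19]{Lew19}
M.~Lewko, \emph{An explicit two-source extractor with min-entropy rate near
$4/9$}, Mathematika \textbf{65} (2019).

\bibitem[Li26]{Li26}
X.~Li, \emph{Asymptotically optimal two source extractors for arbitrary
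constant entropy rate}, arXiv:2611.32086 (2026).

\bibitem[Rao07]{Rao07}
A.~Rao, \emph{An exposition of Bourgain's 2-source extractor},
ECCC TR07-034 (2007).

\bibitem[Raz05]{Raz05}
R.~Raz, \emph{Extractors with weak random seeds}, STOC 2005, 11--20.

\bibitem[Sch79]{Sch79}
A.~Schrijver, \emph{A comparison of the Delsarte and Lov\'asz bounds},
IEEE Trans. Inform. Theory \textbf{25} (1979), 425--429.

\bibitem[SFR25]{SFR25}
M.~Sandfuchs, C.~Ferradini, and R.~Renner, \emph{Randomness from causally
independent processes}, arXiv:2510.05203 (2025).

\bibitem[Sho90]{Sho90}
V.~Shoup, \emph{New algorithms for finding irreducible polynomials over
finite fields}, Math. Comp. \textbf{54} (1990), 435--447.

\bibitem[Tak03]{Tak03}
M.~Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.

\end{thebibliography}

\end{document}
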